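\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cExt}{\mathcal Ext}
\newcommand{\cEnd}{\mathcal End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
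\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\title{Full exceptional collections\\ on rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Bondal--Polishchuk transitivity conjecture for the blow-up of the complex projective plane at any number of very general points. We deduce that it holds in the Grothendieck group of every smooth projective complex rational surface.
\end{abstract}

\tableofcontents

\section{Introduction}

Write $D(X)$ for the bounded derived category of coherent sheaves on a smooth projective complex variety $X$. A sequence $(E_1,\dots,E_m)$ in $D(X)$ is an \emph{exceptional collection} if
\[
\RHom(E_i,E_i)=\bC,\qquad \RHom(E_j,E_i)=0\quad(j>i),
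\]
and it is \emph{full} if it generates $D(X)$. The group $G_m=\bZ^m\rtimes B_m$ acts on full exceptional collections by shifts and mutations. We call two collections \emph{equivalent} if they lie in the same orbit.

\begin{conjecture}[Bondal--Polishchuk \cite{BP}]\label{cj:BP}
Any two full exceptional collections of $D(X)$ are equivalent.
\end{conjecture}

Kuleshov and Orlov \cite{KO} proved this for del Pezzo surfaces. They also showed that every exceptional object there is a shift of a vector bundle or of a line bundle on a $(-1)$-curve. Okawa and Uehara \cite{OU} classified the exceptional sheaves on $\bF_2$, and used deformation to del Pezzo surfaces to prove transitivity in $K_0(\bF_n)$. The conjecture for $\bF_2$ was then established by Ishii, Okawa and Uehara \cite{IOU}. On the other hand, its analogue for triangulated categories is false \cite{CHS}, and Nordskova \cite{Nor} has found a counterexample among smooth projective threefolds. This paper concerns dimension two.

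The proofs in \cite{KO,IOU} depend on the positivity of $-K_X$. Let $X_n$ be the blow-up of $\bP^2$ at $n$ \emph{very general} points, by which we mean points whose affine coordinates are algebraically independent over $\bQ$. For $n\le9$, Krah \cite{Kr1} proved that exceptional collections of line bundles of maximal length on $X_n$ are full and mutually equivalent. For $n\ge 10$ there is no anticanonical divisor, and new phenomena appear. Krah \cite{Kr2} constructed an exceptional collection of maximal length on $X_{10}$ which is not full. Its orthogonal complement is a \emph{phantom}, that is, a nonzero admissible subcategory with vanishing Grothendieck group and Hochschild homology.

Our main result says that the full collections are not affected by these phenomena.

\begin{theorem}\label{th:transitive}
Conjecture~\ref{cj:BP} holds for $X_n$ for every $n\ge0$. Namely, if $h$ is the pull-back of a line and $e_1,\dots,e_n$ are the exceptional curves, then every full exceptional collection of $D(X_n)$ is equivalent to
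\begin{equation}\label{eq:standard}
(\cO,\ \cO(h),\ \cO(2h),\ \cO_{e_1},\dots,\cO_{e_n}).
\end{equation}
\end{theorem}

Most of the work goes into the following structure theorem.

\begin{theorem}\label{th:members}
Every member of a full exceptional collection of $D(X_n)$ is a shift of a vector bundle or of a line bundle on a $(-1)$-curve.
\end{theorem}

\begin{remark}
In contrast with the del Pezzo case, this is false for arbitrary exceptional objects. On $X_{10}$ we have $H^*(\omega^{-1})=0$, so $(\cO,\omega)$ is an exceptional pair with $\RHom(\cO,\omega)=\bC[-2]$. The cone of a nonzero morphism $\cO\to\omega[2]$ is therefore exceptional, and it has two cohomology sheaves of rank one.
\end{remark}

Every rational surface deforms to some $X_n$ or to $\bP^1\times\bP^1$. We can therefore extend the numerical transitivity of \cite[Section 4.2]{OU} from Hirzebruch surfaces to all rational surfaces.

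\begin{theorem}\label{th:numerical}
Let $X$ be any smooth projective complex rational surface, and let $\mathbb E$, $\mathbb E'$ be full exceptional collections of $D(X)$, of length $m$. Then there is $g\in G_m$ such that the members of $g\mathbb E$ and of $\mathbb E'$ have the same classes in $K_0(X)$.
\end{theorem}

Exceptional \emph{bases} of $K_0(X)$ form one orbit only up to isometries of $\Pic X$ and twists by line bundles \cite{Kr1}. Theorem~\ref{th:numerical} determines exactly which of these bases lift to full collections. In particular, an exceptional collection of maximal length whose basis lies outside the standard orbit always has a phantom complement. Here is an explicit case. Let $W_n$ be the Weyl group, generated by the reflections in $e_i-e_{i+1}$ and $h-e_1-e_2-e_3$.

\begin{corollary}\label{cr:phantom}
Let $X$ be the blow-up of $\bP^2$ at $n\ge3$ distinct points, and let $\varphi\notin W_n$ be an isometry of $\Pic X$ which fixes $K_X$. If
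\[
(\cO,\ \cO(\varphi e_1),\dots,\cO(\varphi e_n),\ \cO(\varphi h),\ \cO(2\varphi h))
\]
is an exceptional collection, then its orthogonal complement is a phantom.
\end{corollary}

The collection of \cite{Kr2} has this form. Its non-fullness was proved there by estimating Kuznetsov's height \cite{Kuz1}.

Let us outline the proof of Theorem~\ref{th:members}. Given the last member $E$ of a full collection, we look for a sheaf orthogonal to $E$ which is supported on a nef curve of negative canonical degree. We decompose skyscraper sheaves along the collection and blow up their supports. From the pieces we form a complex orthogonal to $E$ whose cohomology has torsion along a curve through a very general point (Section~\ref{sc:proof}). This is where fullness is used. The complex is the cone of a general morphism, and all its deformations come from varying that morphism. We show that this forces the curve to have negative canonical degree (Section~\ref{sc:cones}), and then forces the torsion to be a direct summand (Section~\ref{sc:families}).

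Decompositions of skyscraper sheaves were used earlier by Pirozhkov \cite{Pir} and by Lin and Zhang \cite{LZ}. The passage from Theorem~\ref{th:members} to Theorem~\ref{th:transitive} uses the numerical results of Perling \cite{Per} and Kuznetsov \cite{Kuz2}, and the induction by contraction from \cite{KO}. For special rational surfaces we prove only the numerical statement, and not transitivity on the collections themselves.

\subsection*{Notations and Conventions}

We work over $\bC$. Surfaces are smooth, connected and projective, with canonical class $K$ and canonical bundle $\omega$. A \emph{curve} is integral but may be singular. It is \emph{$K$-negative} if $K\cdot C<0$. Functors applied to complexes are derived. A \emph{torsion curve} of $Y\in D(X)$ is a curve contained in the support of the torsion subsheaf of some cohomology sheaf $\cH^p(Y)$.

For a projective scheme $Z$ of dimension one, $\Pic^0Z$ is the group of line bundles of degree zero on every component. It is a connected algebraic group, and it surjects onto the Jacobian of the normalization of each component.

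We use two facts about a surface $X$ from \cite[Section 3]{IU}. First, $Y\in D(X)$ is determined by its cohomology sheaves and by classes
$\kappa^p\in\Ext^2(\cH^p(Y),\cH^{p-1}(Y))$.
Any direct sum decomposition of these data comes from one of $Y$. Second, there is a spectral sequence
\begin{equation}\label{eq:ss}
E_2^{i,j}=\bigoplus_p\Ext^i(\cH^p(Y),\cH^{p+j}(Y'))\ \Longrightarrow\ \Ext^{i+j}(Y,Y'),
\end{equation}
whose only differential is $d_2\colon E_2^{0,j}\to E_2^{2,j-1}$, given by $\eta\mapsto\pm\kappa'\eta\pm\eta\kappa$. In particular $E_2^{1,0}$ survives. Hence any family of extensions of $\cH^p(Y)$ by $\cH^p(Y')$, $p\in\bZ$, is the cohomology of an exact triangle $Y'\to\widehat Y\to Y$.

\section{Complexes in complete families}\label{sc:families}

Throughout this section $X$ is a rational surface.

\subsection{Deforming the layers of a complex}

For a subset $\Phi\subset X$ stable under specialization, let $\Gamma_\Phi H$ be the largest subsheaf of a coherent sheaf $H$ with support in $\Phi$. We use only closed subsets, the set of closed points, and the complement of the generic point. Choose for each $p$ a chain $\Phi_1\subset\dots\subset\Phi_r=X$ of such subsets. We call the successive quotients of the filtrations $\Gamma_{\Phi_\bullet}\cH^p(Y)$ the \emph{layers} of $Y$.

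\begin{lemma}\label{lm:lifting}
Let $Y,Y'\in D(X)$. Suppose we are given an extension of each layer of $Y$ by the corresponding layer of $Y'$. Then there is an exact triangle $Y'\to\widehat Y\to Y$ which induces short exact sequences on cohomology sheaves, and the given extensions on layers.
\end{lemma}

\begin{proof}
Let $H,H'$ be sheaves, and put $A=\Gamma_\Phi H$, $A'=\Gamma_\Phi H'$. Given classes in $\Ext^1(A,A')$ and $\Ext^1(H/A,H'/A')$, the obstruction to finding a filtered extension of $H$ by $H'$ which induces them lies in
\[
\Ext^2(H/A,A')\cong\Hom(A',(H/A)\otimes\omega)^\vee=0.
\]
By induction we obtain filtered extensions of $\cH^p(Y)$ by $\cH^p(Y')$ with the given graded pieces. Their filtrations are again given by the $\Gamma_{\Phi_i}$. Now apply \eqref{eq:ss}.
\end{proof}

\begin{definition}
Let $T$ be a smooth irreducible variety. A family $\{Y_t\}_{t\in T}$, given by a perfect complex on $X\times T$, is \emph{complete} if the Kodaira--Spencer map from the tangent space at $t$ to $\Ext^1(Y_t,Y_t)$ is surjective for all $t$.
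\end{definition}

In a family we allow the closed subsets among the $\Phi_i$ to vary algebraically with $t$.

\begin{lemma}\label{lm:complete}
Let $\{Y_t\}$ be a complete family. After shrinking $T$, the following hold for all $t$, where $H^p=\cH^p(Y_t)$.
\begin{enumerate}
\item[(1)] In \eqref{eq:ss} for $Y=Y'=Y_t$, the map $d_2$ is injective on $E_2^{0,1}$.
\item[(2)] For each step $A=\Gamma_{\Phi_i}H^p$ of the filtration, the map $\Ext^1(H^p,H^p)\to\Ext^1(A,H^p/A)$ is zero.
\item[(3)] The layers form flat families, and the resulting morphism from $T$ to the stack of tuples of coherent sheaves on $X$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
By generic flatness we may assume that cohomology sheaves and layers form flat families and commute with base change. Each $\theta\in\Ext^1(Y_t,Y_t)$ is the restriction of the family to a tangent vector. So $\theta$ induces zero on cohomology sheaves, which gives (1). The self-extension of $H^p$ defined by $\theta$ contains a self-extension of $A$. Every self-extension of $H^p$ arises from some $\theta$, so we obtain (2). By Lemma~\ref{lm:lifting} the morphism in (3) is surjective on tangent spaces. Since $T$ is smooth, the morphism is smooth, and hence open.
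\end{proof}

We use (3) as follows. Deform the layers of $Y_t$, independently of each other, over an irreducible base. Then a general member of the deformation is the tuple of layers of some $Y_{t'}$. Moreover $t'$ can be taken in any given open neighbourhood of $t$.

\begin{lemma}\label{lm:fixed}
Let $\{Y_t\}$ be a complete family.
\begin{enumerate}
\item[(1)] For general $t$, no zero-dimensional subsheaf of a cohomology sheaf of $Y_t$ meets a torsion curve of $Y_t$.
\item[(2)] Suppose that $T$ is rational and that a fixed curve $C$ is a torsion curve of $Y_t$ for general $t$. Then $C$ is rational.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take as layers the maximal zero-dimensional subsheaves and the corresponding quotients. The former can be moved off any given curves by translation in local coordinates, while the latter are kept fixed. Apply Lemma~\ref{lm:complete}(3).

(2) Choose $p$ such that the layer $G_t=\Gamma_C\cH^p(Y_t)$ has support $C$, and let $\nu\colon C^\nu\to C\subset X$ be the normalization. The sheaf $\nu^*G_t$ modulo torsion is a vector bundle of rank $\rho>0$. Its determinant gives a rational map $T\dashrightarrow\Pic C^\nu$, which is constant because $T$ is rational. Let $Z$ be a thickening of $C$ on which $G_t$ lives. By Lemma~\ref{lm:complete}(3), the sheaf $G_t\otimes L$ occurs in the family for general $L\in\Pic^0Z$. Hence $\nu^*L^{\rho}$ is trivial for general $L$, and $C^\nu$ has genus zero.
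\end{proof}

\subsection{Splitting off the torsion}

\begin{proposition}\label{pr:splitting}
Let $\{Y_t\}$ be a complete family such that all torsion curves of its general member are $K$-negative. Then for general $t$, every torsion curve $C$ of $Y_t$ and every $p$, the sheaf $\Gamma_C\cH^p(Y_t)$ is pure of dimension one or zero, and $\Gamma_C\cH^p(Y_t)[-p]$ is a direct summand of $Y_t$.
\end{proposition}

\begin{proof}
After passing to an \'etale cover of an open subset of $T$, we may assume that $C$ varies algebraically with $t$. Put $H^p=\cH^p(Y_t)$ and consider
\[
0\to G^p=\Gamma_CH^p\to H^p\to J^p\to0,
\]
with extension class $\varepsilon^p$. Shrink $T$ so that the hypothesis and Lemmas~\ref{lm:complete} and \ref{lm:fixed}(1) hold at every point. Then $G^p$ has no zero-dimensional subsheaf. We shall show that
\begin{equation}\label{eq:two}
\Ext^1(G^p,J^p\otimes\omega)=0,\qquad \Hom(H^{p-1},G^p\otimes\omega)=0.
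\end{equation}
This is enough. By Serre duality it gives $\varepsilon^p=0$ and $\Ext^2(G^p,H^{p-1})=0$. We also have $\Ext^2(J^p,G^{p-1})=\Hom(G^{p-1},J^p\otimes\omega)^\vee=0$. Thus $H^p=G^p\oplus J^p$, and the only possibly nonzero component of $\kappa^p$ is the one from $J^p$ to $J^{p-1}$.

We begin with an observation. Let $B$ be one of $G^p,H^p,J^p$, and let $\bar B$ be its quotient by the maximal zero-dimensional subsheaf. Then $\bar B$ is an iterated extension of a torsion-free sheaf on $X$ and of torsion-free sheaves on $K$-negative curves. As $X$ is rational, $K$ has negative degree with respect to some polarization. Comparing slopes, we obtain
\begin{equation}\label{eq:nilpotent}
\Hom(\bar B,\bar B\otimes\omega^\ell)=0\qquad(\ell\gg0).
\end{equation}

Fix $p$, write $G=G^p$ and $J=J^p$, and let $Z$ be a multiple of $C$ on which $G$ lives. Choose an effective Cartier divisor $\Delta$ on $Z$ of the same degree as $\omega^{-1}|_Z$, supported at smooth points of $C$ where $J$ is locally free. Then $L_0=\omega|_Z(\Delta)$ belongs to $\Pic^0Z$, and $\Delta$ defines a map $\sigma\colon\omega|_Z\to L_0$.

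Suppose that the first group in \eqref{eq:two} is nonzero for general $t$. We may assume that it is nonzero for all $t$. By Lemma~\ref{lm:complete}(3) there is a dense open subset $\Pi\subset\Pic^0Z$ such that $(G\otimes L,J)$ occurs in the family for all $L\in\Pi$. Take $L$ such that $L\otimes L_0^\ell\in\Pi$ for all $\ell\in\bZ$, and take a nonzero element of $\Ext^1(G\otimes L,J\otimes\omega)$. Compose it with elements of
\[
\Psi_J=\Hom(J,J\otimes\omega),\qquad\Psi_G=\Hom(G,G\otimes\omega)
\]
for as long as the result can be kept nonzero. By \eqref{eq:nilpotent} and Lemma~\ref{lm:fixed}(1) this process stops. We obtain a nonzero element of $\Ext^1(G\otimes L\otimes\omega^{-\ell},J)$, for some $\ell\ge1$, which is killed by $\Psi_J$ and $\Psi_G$. Pull it back along the injection
\[
\sigma^\ell\colon G\otimes L\otimes L_0^{-\ell}\to G\otimes L\otimes\omega^{-\ell}.
\]
The result is nonzero, since the cokernel of this injection has finite length and lies where $J$ is locally free. It is still killed by $\Psi_J$ and $\Psi_G$.

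After replacing $t$ by another point of $T$, we therefore have $0\ne\eta\in\Ext^1(G,J)$ killed by $\Psi_J$ and $\Psi_G$. Since $\Ext^2(J,G)=0$, the obstructions to lifting $\eta$ to $\Ext^1(H^p,H^p)$ are
\[
\eta\varepsilon^p\in\Ext^2(J,J)=\Psi_J^\vee,\qquad
\varepsilon^p\eta\in\Ext^2(G,G)=\Psi_G^\vee.
\]
Both vanish by the cyclic symmetry of the trace. This contradicts Lemma~\ref{lm:complete}(2).

Suppose next that the second group in \eqref{eq:two} is nonzero for all $t$. Now twist $G$ while keeping $H^{p-1}$ fixed. Start from a nonzero map $H^{p-1}\to G\otimes L\otimes\omega$ and compose it with elements of $\Hom(H^{p-1},H^{p-1}\otimes\omega)$ and $\Psi_G$ as before. Then compose with the injection $\sigma^\ell\colon G\otimes L\otimes\omega^\ell\to G\otimes L\otimes L_0^\ell$. For some $t\in T$ this produces a nonzero map
\[
\eta\colon H^{p-1}\to G\subset H^p
\]
killed by $\Hom(H^{p-1},H^{p-1}\otimes\omega)$ and $\Psi_G$. It is also killed by $\Hom(H^p,H^p\otimes\omega)$, because such maps send $G$ to $G\otimes\omega$. By Serre duality $\kappa^p\eta=0$ and $\eta\kappa^p=0$. Hence $d_2\eta=0$, which contradicts Lemma~\ref{lm:complete}(1).
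\end{proof}

\begin{definition}
A rational surface is \emph{clean} if every rational curve on it is $K$-negative.
\end{definition}

\begin{corollary}\label{cr:exceptional}
Let $E$ be an exceptional object on a clean surface. Then either $E$ is a shift of a line bundle on a $(-1)$-curve, or all $\cH^p(E)$ are torsion-free.
\end{corollary}

\begin{proof}
Regard $E$ as a complete family over a point. Its cohomology sheaves have no zero-dimensional subsheaves, since these could be moved, contrary to Lemma~\ref{lm:complete}(3). Its torsion curves are rational by Lemma~\ref{lm:fixed}(2), and hence $K$-negative. Suppose there is one, say $C$. As $E$ is indecomposable, Proposition~\ref{pr:splitting} shows that $E$ is a shift of a pure sheaf $G$ with support $C$. From $1=\chi(G,G)=-c_1(G)^2$ we get $c_1(G)=C$ and $C^2=-1$. Thus $C$ is a $(-1)$-curve and $G$ is a line bundle on it.
\end{proof}

\section{Cones of general morphisms}\label{sc:cones}

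In this section $X$ is a clean surface, and $\cE,\cF\in D(X)$ satisfy
\begin{equation}\label{eq:EF}
\Ext^1(\cE,\cE)=\Ext^1(\cF,\cF)=\Ext^2(\cF,\cE)=0.
\end{equation}
Our goal is the following result.

\begin{theorem}\label{th:cones}
Every positive integer has a positive multiple $N$ with the following property. Let $Y$ be the cone of a general morphism $\cE^{\oplus N}\to\cF^{\oplus N}$, and let $C$ be a torsion curve of $Y$. Then $C$ is $K$-negative, and some shift of a pure sheaf with support $C$ is a direct summand of $Y$.
\end{theorem}

\subsection{Generic exactness}

Put $W=\Hom(\cE,\cF)$ and let $\Lambda$ be the tensor algebra on $W^\vee$. A left $\Lambda$-module structure on a finite-dimensional vector space $M$ is the same as an element of $W\otimes\End M$. It defines
\[
Y(M)=\Cone(\cE\otimes M\to\cF\otimes M).
\]
To make this functorial, let $S$ be a homogeneous coordinate ring of $X$. Represent $\cE,\cF$ by bounded complexes of finitely generated graded $S$-modules in such a way that a basis of $W$ is represented by chain maps. Then $Y(M)$ is represented by $\mathbf Y\otimes_\Lambda M$, where $\mathbf Y=\Cone(\cE\otimes\Lambda\to\cF\otimes\Lambda)$.

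By \eqref{eq:EF}, every morphism $Y(M)\to Y(M')[1]$ factors as
\[
Y(M)\to\cE\otimes M[1]\to\cF\otimes M'[1]\to Y(M')[1].
\]
In other words,
\begin{equation}\label{eq:onto}
\Ext^1_\Lambda(M,M')\to\Ext^1(Y(M),Y(M'))\quad\text{is surjective.}
\end{equation}
In particular the cones form a complete family over the affine space $W\otimes\End\bC^N$.

We want the layers of $Y(M)$ to be exact functors of $M$, and this requires a restriction on $M$. Call a square matrix $A$ over $\Lambda$ \emph{full} if it acts invertibly on some nonzero finite-dimensional module. Let $\Lambda_A$ be the algebra obtained by universally inverting $A$, and let $\cM_A$ be the category of its finite-dimensional left modules. As a subcategory of $\Lambda$-modules, $\cM_A$ is closed under extensions. A block sum of full matrices is full, and to \emph{enlarge} $A$ means to add a full block. By theorems of Amitsur and Cohn, the direct limit
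\[
\bD=\varinjlim_A\Lambda_A
\]
is a skew field, the \emph{free field} on $W^\vee$. See \cite{Ami} and \cite[Chapter 7]{Coh}, and see \cite{IQS} for the equivalence of the various definitions of fullness.

\begin{lemma}\label{lm:exact}
Let $Z\subset X$ be a finite union of curves. Let $T^p(M)$ be the torsion subsheaf of $\cH^p(Y(M))$, and put $G^p(M)=T^p(M)/\Gamma_ZT^p(M)$. For sufficiently large $A$, each of the functors $\cH^p(Y(-))$, $T^p$, $G^p$ on $\cM_A$ is the sheafification of $P_A\otimes_{\Lambda_A}-$, where $P_A$ is a finitely presented graded $S\otimes\Lambda_A$-module which is free over $\Lambda_A$. In particular these functors are exact and send families of modules to flat families of sheaves.
\end{lemma}

\begin{proof}
The ring $S\otimes\bD$ is Noetherian, being a quotient of a polynomial ring over $\bD$ in central variables. A finitely generated graded right module $P$ has a presentation over that polynomial ring whose relations form a monic Gr\"obner basis. These relations, and the identities in Buchberger's criterion, involve finitely many coefficients. So for large $A$ the module $P$ descends to a finitely presented graded $S\otimes\Lambda_A$-module $P_A$ in which the standard monomials form a $\Lambda_A$-basis. For $M\in\cM_A$ let $P(M)$ be the sheaf associated with $P_A\otimes_{\Lambda_A}M$.

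After enlarging $A$, a short exact sequence over $S\otimes\bD$ descends to a right exact sequence. Its tensor product with $M$ is exact, since the dimensions in each degree add up. Hence, for any finite set of homomorphisms and $A$ large, the operation $P\mapsto P(M)$ commutes with their kernels, images and cokernels. The same holds for left modules, which we specialize by tensoring with $M^\vee$.

Applying this to the differentials of $\mathbf Y\otimes_\Lambda\bD$, we get a module $H$ with $H(M)=\cH^p(Y(M))$. Choose a presentation $P_1\to P_0\to H\to0$ by finitely generated free $S\otimes\bD$-modules, and another such free module $P$ with an exact sequence of duals $P^\vee\to P_0^\vee\to P_1^\vee$. This gives a map $H\to P$ such that $P(M)^\vee\to H(M)^\vee$ is surjective. Thus the kernel of $H(M)\to P(M)$ is the torsion subsheaf, and $T=\ker(H\to P)$ satisfies $T(M)=T^p(M)$.

Finally, let $g_1,\dots,g_r\in S$ be equations of $Z$ of a common degree $d$. Let $T'\subset T$ consist of the elements killed by a power of $(g_1,\dots,g_r)$, and put $G=T/T'$. Then a single power kills $T'$, and $(g_i)\colon G\to G(d)^{\oplus r}$ is injective. Both properties specialize, so $G(M)=G^p(M)$.
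\end{proof}

\begin{lemma}\label{lm:products}
Let $A$ be as in Lemma~\ref{lm:exact} and put $G=G^p$. For $M,M',M''\in\cM_A$, the map $\Ext^1_\Lambda(M,M')\to\Ext^1(G(M),G(M'))$ is surjective, and the Yoneda product
\[
\Ext^1(G(M),G(M'))\times\Ext^1(G(M''),G(M))\to\Ext^2(G(M''),G(M'))
\]
is zero.
\end{lemma}

\begin{proof}
The sheaf $G(M)$ is a layer of $Y(M)$, so the first assertion follows from Lemma~\ref{lm:lifting} and \eqref{eq:onto}. Lift two given classes to extensions of modules. Since $\Lambda$ is hereditary, there is a module with a three-step filtration which realizes both extensions. It belongs to $\cM_A$. Applying the exact functor $G$ gives a filtered sheaf realizing the two given classes, so their product is zero.
\end{proof}

\subsection{Curves that move}

We now choose $Z$. First apply Lemma~\ref{lm:exact} with $Z=\emptyset$ and pick a nonzero $M_0\in\cM_A$. Let $Z$ be the union of the torsion curves of $Y(M_0)$. Enlarge $A$ so that the lemma holds for this $Z$. We consider only dimensions $N$ divisible by $\dim M_0$ for which the open subset
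\[
R_N\subset W\otimes\End\bC^N
\]
of modules in $\cM_A$ is nonempty. If a fixed curve is a torsion curve of $Y(M)$ for general $M\in R_N$, then it lies in $Z$. Indeed, $M$ specializes to a direct sum of copies of $M_0$, and the $T^p$ are flat along this specialization.

Fix $p$ and put $G=G^p$. The sheaves $G(M)$ have rank zero and form a flat family over $R_N$. They define a relative effective Cartier divisor
\[
D_N\subset X\times R_N,
\]
whose fibre over $M$ is the one-cycle of $G(M)$. Every prime component of $D_N$ is flat and surjective over $R_N$. It also dominates $X$, by the choice of $Z$.

\begin{lemma}\label{lm:sameclass}
After multiplying $N$ by any sufficiently large power of $2$, all curves in the support of $G(M)$, for general $M\in R_N$, have the same class in $\Pic X$.
\end{lemma}

\begin{proof}
Under the direct sum map $R_N\times R_N\to R_{2N}$, the divisor $D_{2N}$ pulls back to $\mathrm{pr}_1^*D_N+\mathrm{pr}_2^*D_N$. The two summands have no common component. Each prime component of $D_{2N}$ is invariant under the connected group $GL_{2N}$. Its pull-back is therefore symmetric, so it equals $\mathrm{pr}_1^*B+\mathrm{pr}_2^*B$ for some divisor $0<B\le D_N$. It follows that the number of components, counted with multiplicity, does not increase from $D_N$ to $D_{2N}$. After repeated doubling it is constant. Then every $B$ arising above is prime.

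The curves in a general fibre of one prime component of $D_N$ all have the same class. Let $B_1\ne B_2$ be two prime components. Choose a very general point $x\in X$, and then $M_1,M_2$ such that $(x,M_i)$ is a very general point of $B_i$. Near $x$ the sheaf $G(M_i)$ is supported on a single curve $C_i=\{c_i=0\}$, and it is the cokernel of a diagonal matrix $P_i$ whose entries are positive powers of $c_i$. It suffices to prove that $C_1=C_2$, so suppose otherwise.

Write $D_{2N}=D'+D''$, where $D'$ collects the components with $B=B_1$. Near $x$, the fibre of $D'$ over $M_1\oplus M_2$ is supported on $C_1$, and that of $D''$ on $C_2$.

The point $x$ is isolated in the support of $\cExt^1(G(M_2),G(M_1))$, and the global $\Ext^1$ surjects onto the sections of this sheaf. The same holds with the indices exchanged. By Lemma~\ref{lm:products}, any two local extension classes at $x$, one in each direction, come from extensions of modules. Insert the corresponding cocycles, multiplied by $s$ and $t$, as the off-diagonal blocks of $M_1\oplus M_2$. Modulo $(s^2,t^2)$, the resulting flat family of sheaves has near $x$ a presentation matrix
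\[
P=\begin{pmatrix}P_1&s\alpha\\ t\beta&P_2\end{pmatrix}+st\gamma,
\]
where the matrices $\alpha,\beta$ over $\cO_{X,x}$ can be prescribed arbitrarily. At $s=t=0$ we have
\[
\partial_s\partial_t\log\det P=\tr(P_1^{-1}\gamma_{11})+\tr(P_2^{-1}\gamma_{22})-\tr(P_1^{-1}\alpha P_2^{-1}\beta).
\]
Now $\det P$ is a product of local equations of $D'$ and $D''$. So the left side lies in $\cO_{X,x}[c_1^{-1}]+\cO_{X,x}[c_2^{-1}]$, as do the first two terms on the right. But we can choose $\alpha,\beta$ so that the last trace is $1/(c_1c_2)$. This does not lie in that sum, because $c_1,c_2$ is a regular sequence. We have reached a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cones}]
Choose $N$ so that Lemma~\ref{lm:sameclass} holds for all $p$. By Proposition~\ref{pr:splitting}, it is enough to show that all torsion curves of $Y(M)$ are $K$-negative for general $M\in R_N$. Those contained in $Z$ are rational by Lemma~\ref{lm:fixed}(2), and hence $K$-negative because $X$ is clean.

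The others lie in the support of $G(M)=G^p(M)$ for some $p$. Suppose that one of them is not $K$-negative. By Lemma~\ref{lm:sameclass}, $K$ then has nonnegative degree on every curve in $\Supp G(M)$. Let $Z'$ be the scheme defined by the annihilator of $G(M)$. Choose an effective Cartier divisor $\Delta$ on $Z'$, supported at general points, such that $L_0=\omega|_{Z'}(-\Delta)$ lies in $\Pic^0Z'$. By Lemma~\ref{lm:complete}(3), for general $L\in\Pic^0Z'$ both
\[
G_1=G(M)\otimes L,\qquad G_2=G(M)\otimes L\otimes L_0
\]
are values of $G$ at general points of $R_N$. The divisor $\Delta$ gives a map $\phi\colon G_2\to G_1\otimes\omega$ which is an isomorphism at the generic point of each curve in $Z'$.

The family of divisors $D_N$ is not constant, so it has nonzero derivative at a general point of $R_N$. Hence there is $\eta\in\Ext^1(G_1,G_1)$ with nonzero germ at the generic point of some curve. Then $\eta\phi\ne0$ in $\Ext^1(G_2,G_1\otimes\omega)$. By Serre duality there is $\theta\in\Ext^1(G_1,G_2)$ with $\tr(\theta\eta\phi)\ne0$. Thus $\theta\eta\ne0$, which contradicts Lemma~\ref{lm:products}.
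\end{proof}

\section{Proof of Theorem~\ref{th:members}}\label{sc:proof}

Call a rational surface \emph{stably clean} if, for every $n\ge0$, its blow-up at a very general $n$-tuple of points is clean.

\begin{lemma}\label{lm:clean}
The surfaces $X_n$ are stably clean. Contracting a $(-1)$-curve preserves stable cleanness.
\end{lemma}

\begin{proof}
For the first assertion it suffices to show that all $X_n$ are clean. We recall the argument of de Fernex \cite{dF}. Fix a nonzero class $\gamma$ with $K\cdot\gamma\ge0$. Consider the configurations of $n$ distinct points whose blow-up carries a stable map of genus zero and class $\gamma$. They form a closed subset defined over $\bQ$, and we must show that it is proper. Take very general points on a smooth cubic, with strict transform $B$. Then restriction from the Picard group of the blow-up to $\Pic B$ is injective. An effective divisor of class $\gamma$ with rational components does not contain $B$. Since $\gamma\cdot B\le0$, it is disjoint from $B$, and so $\gamma=0$. Hence no such divisor exists.

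The second assertion holds because taking the strict transform of a curve under a blow-up does not decrease its canonical degree.
\end{proof}

We prove Theorem~\ref{th:members} for every stably clean surface $X$. Let $(E_1,\dots,E_m)$ be a full exceptional collection. Any member can be moved to the last place by mutating the others, so we consider $E=E_m$. By Corollary~\ref{cr:exceptional} we may assume that its cohomology sheaves are torsion-free.

\begin{proposition}\label{pr:curve}
There are a nef $K$-negative curve $C\subset X$ and a pure sheaf $G$ with support $C$ such that $\RHom(E,G)=0$.
\end{proposition}

The next two subsections prove this proposition.

\subsection{Decomposing a point}

List the objects $E_j[d]$, with $d$ in a sufficiently large finite range, as $A_1,\dots,A_r$. Order them by decreasing $j$, and for fixed $j$ by increasing $d$. Then
\begin{equation}\label{eq:order}
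\Ext^{i}(A_s,A_t)=0\qquad(s<t,\ i\ge0).
\end{equation}
For $x\in X$ put $Q_0=\cO_x$, and define successively
\[
V_s=\Hom(A_s,Q_{s-1}),\qquad Q_s=\Cone(V_s\otimes A_s\to Q_{s-1}).
\]
Since the collection is full, $Q_r=0$. We get exact triangles $U_s\to\cO_x\to Q_s$ in which $U_s$ is an iterated extension of the $A_t$ with $t\le s$, and $Q_s$ is an iterated extension of the $A_t$ with $t>s$. Let $s_0$ be the last index for which $A_{s_0}$ is a shift of $E$.

These objects form algebraic families over a dense open subset of $X$. We take $x$ general, so that all $\cH^p(E_j)$ are locally free near $x$. Let $\pi$ be the blow-up at $x$, with exceptional curve $e$. By adjunction, $U_s\to\cO_x=\pi_*\cO_e$ defines an object
\[
F_s=\Cone(\pi^*U_s\to\cO_e).
\]
We have $\pi_*F_s=Q_s$, and exact triangles
\begin{equation}\label{eq:step}
V_{s+1}\otimes\pi^*A_{s+1}\to F_s\to F_{s+1}.
\end{equation}
For a sheaf $B$ on the blow-up, write $\deg B=c_1(B)\cdot e$.

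\begin{claim}\label{cl:jump}
There are $s\ge s_0$ and $p$ such that the image of
\[
V_{s+1}\otimes\pi^*\cH^p(A_{s+1})\to\cH^p(F_s)
\]
has positive degree.
\end{claim}

\begin{proof}
The map $U_{s_0}=\RHom(E,\cO_x)\otimes E\to\cO_x$ is nonzero, since $E$ has full support. Therefore $\cH^{-1}(F_{s_0})$ is the kernel of a surjection $\pi^*\cH^0(U_{s_0})\to\cO_e$, and it has degree $1$. At the other end, $F_r=\Cone(\pi^*\cO_x\to\cO_e)=\cO_e(-1)[2]$, so $\cH^{-1}(F_r)=0$. Let $I^p$ denote the image in the statement. The sheaves $\pi^*\cH^p(A_{s+1})$ have degree zero, so \eqref{eq:step} gives
\[
\deg\cH^{-1}(F_{s+1})=\deg\cH^{-1}(F_s)-\deg I^{-1}-\deg I^0.
\]
Hence $I^{-1}$ or $I^0$ has positive degree for some $s\ge s_0$.
\end{proof}

Fix such $s$ and $p$, valid for general $x$. Write $A=A_{s+1}$ and $H=\cH^p(A)$; these do not depend on $x$. The sheaf $H$ has positive rank. Write $U_x,Q_x,F_x,V_x$ for $U_s,Q_s,F_s,V_{s+1}$.

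Now let $\pi\colon\widetilde X\to X$ be the blow-up at very general points $x_1,\dots,x_n$, with exceptional curves $e_i$. The number $n$ will be chosen later. Let $F_i$ be the pull-back of $F_{x_i}$ to $\widetilde X$, and for integers $a\ge0$, $b>0$ put
\[
\cE=\pi^*A^{\oplus a},\qquad\cF=\bigoplus_{i=1}^nF_i^{\oplus b}.
\]

\begin{claim}\label{cl:EF}
The objects $\cE,\cF$ satisfy \eqref{eq:EF}. Moreover
\[
\RHom(\pi^*E,\cE)=\RHom(\pi^*E,\cF)=0,\qquad\Hom(\pi^*A,F_i)=V_{x_i}.
\]
\end{claim}

\begin{proof}
Recall that $\RHom(\cO_{e_i},\pi^*(-))=0$. The group $\Ext^1(F_i,F_j)$ lies in an exact sequence between
\[
\Hom(\pi^*U_{x_i},F_j)=\Hom(U_{x_i},Q_{x_j})\quad\text{and}\quad
\Ext^1(\cO_{e_i},F_j)=\Ext^1(\cO_{e_i},\cO_{e_j}).
\]
The first vanishes by \eqref{eq:order}, and the second is also zero. Similarly $\Ext^2(F_i,\pi^*A)=\Ext^1(U_{x_i},A)=0$, and $\pi^*A$ is exceptional. The remaining assertions follow from $\pi_*F_i=Q_{x_i}$ and $s\ge s_0$.
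\end{proof}

\subsection{Producing a torsion curve}

We choose $n,a,b$ so that a general morphism $\cE^{\oplus N}\to\cF^{\oplus N}$ is generically invertible on a suitable subquotient of $H$.

For a subsheaf $H'\subset H$, let $I_x(H')$ be the image of $V_x\otimes\pi^*H'$ in $\cH^p(F_x)$, and let $\rho_x(H')$ be its rank. This number depends only on the generic fibre of $H'$, which is a vector space over $\bC(X)$. Let $\rho(H')$ be its value for general $x$.

Construct a filtration $0=H_0\subset H_1\subset\dots\subset H_l=H$ with strictly increasing ranks as follows. Among the $H'\supset H_{k-1}$ of larger rank, consider those which minimize
\[
\frac{\rho(H')-\rho(H_{k-1})}{\rank H'-\rank H_{k-1}}.
\]
Let $H_k$ be one of smallest rank among them, taking $H_k=H$ if that rank is $\rank H$. Call the minimum $\mu_k$. By construction $\mu_1\le\dots\le\mu_l$.

\begin{claim}\label{cl:stable}
Let $n\gg0$ and let $x_1,\dots,x_n$ be very general. Then for all $k$ and all $H_{k-1}\subset H'\subset H_k$,
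\[
\sum_{i=1}^n\bigl(\rho_{x_i}(H')-\rho_{x_i}(H_{k-1})\bigr)\ge n\mu_k\rank(H'/H_{k-1}),
\]
with equality for $H'=H_k$.
\end{claim}

\begin{proof}
Choose a countable algebraically closed field $k_0\subset\bC$ over which all the data, including the $H_k$, are defined. Take $(x_1,\dots,x_n)$ generic over $k_0$. Then $\rho_{x_i}(H_k)=\rho(H_k)$, which gives the equality. It remains to treat $H'$ of rank strictly between those of $H_{k-1}$ and $H_k$. By the choice of $H_k$,
\[
\rho(H')-\rho(H_{k-1})\ge\mu_k\rank(H'/H_{k-1})+\frac1{\rank H}.
\]
The generic fibre of $H'$ is a point of a Grassmannian. So it is defined over an extension $k'$ of $k_0(X)$ of transcendence degree at most $c=(\rank H)^2$. The coordinates of the $x_i$ have transcendence degree $2n$ over $k_0(X)$, and hence at least $2n-c$ over $k'$. Thus all but at most $c$ of the $x_i$ are generic over $k'$, and for these $\rho_{x_i}(H')=\rho(H')$. The left side of the asserted inequality therefore exceeds the right side by at least $n/\rank H-c\,\rho(H)$. This is positive for $n\gg0$, independently of $H'$.
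\end{proof}

Fix such $n$ and such points, with $\widetilde X$ clean. Put
\[
L_k=H_k/H_{k-1},\qquad \bar I_{i,k}=I_{x_i}(H_k)/I_{x_i}(H_{k-1}),
\]
and regard all these as sheaves on $\widetilde X$. By generality, $H_k$ and $L_k$ are free near every $e_j$, and the sheaves attached to $x_i$ are free near $e_j$ for $j\ne i$. By Claim~\ref{cl:jump} there is an index $u$ with
\[
c_1(\bar I_{1,u})\cdot e_1>0.
\]
Choose $b>0$ such that all $bn\mu_k$ are integers, and put $a=bn\mu_u$. A morphism $f\colon\cE^{\oplus N}\to\cF^{\oplus N}$ is a linear map $\bC^{aN}\to\bigoplus_iV_{x_i}^{\oplus bN}$. It induces maps
\[
f_{\le k}\colon H_k^{\oplus aN}\to\bigoplus_iI_{x_i}(H_k)^{\oplus bN},\qquad
f_k\colon L_k^{\oplus aN}\to\bigoplus_i\bar I_{i,k}^{\oplus bN}.
\]

\begin{claim}\label{cl:rank}
For sufficiently divisible $N$ and general $f$, the map $f_k$ is generically injective for $k\ge u$ and generically surjective for $k\le u$.
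\end{claim}

\begin{proof}
We use the formula for noncommutative rank \cite{FR,IQS}; compare the theorem on determinantal semi-invariants in \cite{DW}. Let $\mathcal B$ be a linear space of maps $L\to I$ between finite-dimensional spaces over an infinite field. Suppose $\dim\mathcal BL'\ge\dim L'$ for all subspaces $L'\subset L$. The formula says that then, for sufficiently divisible $N$, a general $N\times N$ matrix with entries in $\mathcal B$ is injective.

Apply this over $\bC(X)$ to the span $\mathcal B$ of the maps $f_k$ with $N=1$. This span is stable under right multiplication by $a\times a$ matrices. So it suffices to test subspaces of the form $(H'/H_{k-1})^{\oplus a}$. By Claim~\ref{cl:stable}, the image of such a subspace has dimension at least $bn\mu_k\rank(H'/H_{k-1})$. For $k\ge u$ we have $bn\mu_k\ge a$, and injectivity follows. For $k\le u$, the same argument shows that $f_k$ is generically injective on $bn\mu_kN$ of the $aN$ copies of $L_k$. These copies have the same total rank as the target, so $f_k$ is generically surjective. Finally $\bC$ is Zariski dense in $\bC(X)$, so a general $f$ with complex coefficients has these properties.
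\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:curve}]
By Claim~\ref{cl:EF} we can choose $N$ and a general $f$ for which both Theorem~\ref{th:cones} and Claim~\ref{cl:rank} hold. Put $Y=\Cone(f)$.

The sheaf $B=\operatorname{coker}f_{\le u}$ is torsion, and it surjects onto $\bar B=\operatorname{coker}f_u$. For $k\ge u$ the map $f_k$ is injective near $e_1$, since it is generically injective and its source is free there. This has two consequences. First, the natural map
\[
B\to\operatorname{coker}f_{\le l}\subset\operatorname{coker}\cH^p(f)\subset\cH^p(Y)
\]
is injective near $e_1$. Second,
\[
c_1(\bar B)\cdot e_1=bN\,c_1(\bar I_{1,u})\cdot e_1>0.
\]
So $\Supp\bar B$ contains a curve $\widetilde C$ with $\widetilde C\cdot e_1>0$, and $\widetilde C$ is a torsion curve of $Y$.

By Theorem~\ref{th:cones}, the curve $\widetilde C$ is $K$-negative, and a shift of a pure sheaf $\widetilde G$ with support $\widetilde C$ is a direct summand of $Y$. Claim~\ref{cl:EF} gives $\RHom(\pi^*E,\widetilde G)=0$. The curve $\widetilde C$ is none of the $e_i$, so $G=\pi_*\widetilde G$ is a pure sheaf with support $C=\pi(\widetilde C)$. It satisfies $\RHom(E,G)=0$, and
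\[
K_X\cdot C\le K_{\widetilde X}\cdot\widetilde C<0.
\]
Finally, $C$ contains the very general point $x_1$, while $X$ has only countably many curves of negative self-intersection. Hence $C$ is nef.
\end{proof}

\subsection{Conclusion of the proof}

Let $G$ and $C$ be as in Proposition~\ref{pr:curve}, and put $H^q=\cH^q(E)$. For any torsion-free sheaf $B$ we have $\Ext^2(B,G)=\Hom(G,B\otimes\omega)^\vee=0$. Thus \eqref{eq:ss} degenerates for $\RHom(E,G)$, and $\RHom(H^q,G)=0$ for all $q$. In particular the finite length sheaf $\cExt^1(H^q,G)=\cExt^1(H^q,\cO)\otimes G$ vanishes, so $H^q$ is locally free along $C$. The vector bundles $B^q=(H^q)^{\vee\vee}$ therefore also satisfy $\RHom(B^q,G)=0$.

\begin{claim}\label{cl:last}
We have $\Hom(B^q,B^{q'}\otimes\omega)=0$ for all $q,q'$.
\end{claim}

\begin{proof}
Let $I$ be the image of a nonzero map, and let $I'$ be the saturation of $I\otimes\omega^{-1}$ in $B^{q'}$. As $I$ is a quotient of $B^q$, we have $\Hom(I,G)=0$, and so $\chi(I,G)\le0$. Also $\Ext^1(I',G)=\Ext^2(B^{q'}/I',G)=0$, and so $\chi(I',G)\ge0$. But $c_1(I')=c_1(I)-(\rank I)K+\Delta$ with $\Delta\ge0$, and Riemann--Roch gives
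\[
\chi(I',G)=\chi(I,G)+(\rank I)\,K\cdot c_1(G)-\Delta\cdot c_1(G)<0.\qedhere
\]
\end{proof}

The claim implies $\Ext^2(H^q,H^{q-1})=0$. So $E$ is the direct sum of its shifted cohomology sheaves. Being indecomposable, it is a shift of a single torsion-free sheaf $H$. The claim also gives $H^2(X,\cEnd\,H)=H^2(X,\cEnd\,H^{\vee\vee})=0$. Thus $\Ext^1(H,H)=0$ surjects onto the sections of the finite length sheaf $\cExt^1(H,H)=\cExt^1(H,\cO)\otimes H$. Hence $H$ is locally free. This proves Theorem~\ref{th:members} for all stably clean surfaces. \qed

\section{Transitivity, and its consequences via deformation}

\subsection{Proof of Theorem~\ref{th:transitive}}

A clean surface has no smooth rational curve of self-intersection less than $-1$. If its Picard rank is at least $3$, it is therefore a blow-up of $\bP^2$. In every such presentation the points are distinct and no three are collinear. We call the collection \eqref{eq:standard} attached to any presentation \emph{standard}. It is full by \cite{Orl}.

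\begin{lemma}\label{lm:standard}
On a clean surface of Picard rank at least $4$, all standard collections and all their twists by line bundles are equivalent.
\end{lemma}

\begin{proof}
By Nagata's theorem \cite{Nag}, the bases $(h,e_1,\dots,e_n)$ of two presentations differ by an element of $W_n$. Since no three points are ever collinear, one presentation is obtained from the other by a sequence of permutations of the points and of quadratic transformations centred at the first three. A permutation is realized by mutations, because the $\cO_{e_i}$ are mutually orthogonal. A quadratic transformation leaves $e_4,\dots,e_n$ unchanged. The first six members of the two collections are then pulled back from full exceptional collections on one del Pezzo surface of degree $6$, and these are equivalent by \cite{KO}.

Twisting commutes with mutations, so the line bundles preserving the orbit form a subgroup of $\Pic X$. By symmetry it suffices to show that this subgroup contains $\cO(h)$ and $\cO(e_1)$. Both fix $\cO_{e_2},\dots,\cO_{e_n}$. Both send the first four members to the pull-back of a full exceptional collection on $\bF_1$. We conclude by \cite{KO} again.
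\end{proof}

We prove Conjecture~\ref{cj:BP} for all stably clean surfaces $X$, by induction on the Picard rank. If that rank is at most $3$, then $X$ is a del Pezzo surface and \cite{KO} applies.

Otherwise $\rank K_0(X)\ge5$. In this case every exceptional basis of $K_0(X)$ can be mutated into one containing a class of rank zero. This is a theorem of Perling \cite{Per}; see also \cite[Section 5]{Kuz2}. So a given full exceptional collection is equivalent to one whose last member has rank zero. By Section~\ref{sc:proof}, that member is a shift of $\cO_C(k)$ for a $(-1)$-curve $C$.

Let $\sigma\colon X\to X'$ be the contraction of $C$. After a shift and a twist by $\cO(kC)$, the last member becomes $\cO_C$. The other members then form a full exceptional collection of $\cO_C^\perp=\sigma^*D(X')$. By Lemma~\ref{lm:clean} and induction, it is equivalent to the pull-back of a standard collection on $X'$. Appending $\cO_C$ gives a standard collection on $X$. Thus the given collection is equivalent to a twist of a standard one, and Lemma~\ref{lm:standard} finishes the proof. \qed

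\subsection{Numerical transitivity}

We follow the deformation method of \cite[Section 4.2]{OU}. It rests on the following fact \cite{Hu,BOR}. In a smooth projective family, a full exceptional collection on one fibre extends, over an \'etale neighbourhood in the base, to perfect complexes which form a full exceptional collection on every fibre.

\begin{proof}[Proof of Theorem~\ref{th:numerical}]
We may assume that $X$ is an iterated blow-up of a Hirzebruch surface $\bF_d$. Deform $\bF_d$ to $\bF_0$ or $\bF_1$, and let the successive centres vary. This places $X$ in a smooth projective family over a smooth irreducible base, whose very general fibre is $\bF_0$ or some $X_n$. Extend $\mathbb E$ and $\mathbb E'$ over a common \'etale neighbourhood, and choose a very general fibre $X'$ over a small analytic ball around the point corresponding to $X$.

Parallel transport gives an isomorphism $K_0(X)\cong K_0(X')$. It preserves the Euler form and the classes of the members of both collections. By Theorem~\ref{th:transitive}, or by \cite{KO} for $\bF_0$, some $g\in G_m$ sends one collection to the other on $X'$. The action of $g$ on classes depends only on the Euler form. So $g\mathbb E$ and $\mathbb E'$ have the same classes on $X$.
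\end{proof}

\begin{proof}[Proof of Corollary~\ref{cr:phantom}]
The collection has maximal length, so its orthogonal complement has vanishing Grothendieck group and Hochschild homology. Suppose that the collection is full. By deformation, the line bundles with the same classes form a full exceptional collection on some $X_n$. For each $i$ we can mutate it so that $\cO$ and $\cO(\varphi e_i)$ become adjacent. Since $\chi(\cO(\varphi e_i))=1$, mutating this pair gives a member of a full collection with rank zero and first Chern class $\pm\varphi e_i$. By Theorem~\ref{th:members} and $K\cdot\varphi e_i=-1$, the class $\varphi e_i$ is that of a $(-1)$-curve.

These $n$ curves are disjoint, so contracting them gives $\bP^2$. The pull-back of a line has class $(-K+\sum\varphi e_i)/3=\varphi h$. Nagata's theorem now gives $\varphi\in W_n$, contrary to the assumption.
\end{proof}

\begin{thebibliography}{Kuz2}

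\bibitem[Ami]{Ami} S.~A. Amitsur, \emph{Rational identities and applications to algebra and geometry}, J. Algebra \textbf{3} (1966).

\bibitem[BOR]{BOR} P. Belmans, S. Okawa and A.~T. Ricolfi, \emph{Moduli spaces of semiorthogonal decompositions in families}, arXiv:2002.03303.

\bibitem[BP]{BP} A.~I. Bondal and A.~E. Polishchuk, \emph{Homological properties of associative algebras: the method of helices}, Russian Acad. Sci. Izv. Math. \textbf{42} (1994).

\bibitem[CHS]{CHS} W. Chang, F. Haiden and S. Schroll, \emph{Braid group actions on branched coverings and full exceptional sequences}, Adv. Math. (2025).

\bibitem[Coh]{Coh} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[dF]{dF} T. de Fernex, \emph{Negative curves on very general blow-ups of $\bP^2$}, in Projective varieties with unexpected properties, de Gruyter, 2005.

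\bibitem[DW]{DW} H. Derksen and J. Weyman, \emph{Semi-invariants of quivers and saturation for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. \textbf{13} (2000).

\bibitem[FR]{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. \textbf{52} (2004).

\bibitem[Hu]{Hu} X. Hu, \emph{Exceptional collections and deformations}, arXiv:1805.04050.

\bibitem[IOU]{IOU} A. Ishii, S. Okawa and H. Uehara, \emph{Exceptional collections on $\Sigma_2$}, arXiv:2107.03051.

\bibitem[IU]{IU} A. Ishii and H. Uehara, \emph{Autoequivalences of derived categories on the minimal resolutions of $A_n$-singularities on surfaces}, J. Differential Geom. \textbf{71} (2005).

\bibitem[IQS]{IQS} G. Ivanyos, Y. Qiao and K.~V. Subrahmanyam, \emph{Non-commutative Edmonds' problem and matrix semi-invariants}, Comput. Complexity \textbf{26} (2017).

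\bibitem[Kr1]{Kr1} J. Krah, \emph{Mutations of numerically exceptional collections on surfaces}, arXiv:2211.07724.

\bibitem[Kr2]{Kr2} J. Krah, \emph{A phantom on a rational surface}, Invent. Math. \textbf{235} (2024).

\bibitem[KO]{KO} S.~A. Kuleshov and D.~O. Orlov, \emph{Exceptional sheaves on del Pezzo surfaces}, Russian Acad. Sci. Izv. Math. \textbf{44} (1995).

\bibitem[Kuz1]{Kuz1} A. Kuznetsov, \emph{Height of exceptional collections and Hochschild cohomology of quasiphantom categories}, J. Reine Angew. Math. \textbf{708} (2015).

\bibitem[Kuz2]{Kuz2} A. Kuznetsov, \emph{Exceptional collections in surface-like categories}, Sb. Math. \textbf{208} (2017).

\bibitem[LZ]{LZ} X. Lin and S. Zhang, \emph{Functorial height and Orlov's rationality conjecture}, arXiv:2611.23707.

\bibitem[Nag]{Nag} M. Nagata, \emph{On rational surfaces II}, Mem. Coll. Sci. Univ. Kyoto Ser. A Math. \textbf{33} (1960).

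\bibitem[Nor]{Nor} A. Nordskova, \emph{Disconnected $\mathrm{Stab}(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

\bibitem[OU]{OU} S. Okawa and H. Uehara, \emph{Exceptional sheaves on the Hirzebruch surface $\bF_2$}, Int. Math. Res. Not. (2015).

\bibitem[Orl]{Orl} D.~O. Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Russian Acad. Sci. Izv. Math. \textbf{41} (1993).

\bibitem[Per]{Per} M. Perling, \emph{Combinatorial aspects of exceptional sequences on (rational) surfaces}, Math. Z. \textbf{288} (2018).

\bibitem[Pir]{Pir} D. Pirozhkov, \emph{Admissible subcategories of del Pezzo surfaces}, Adv. Math. \textbf{424} (2023).

\end{thebibliography}

\end{document}
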